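\documentclass[12pt,leqno]{article}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
\newcommand{\R}{{\bf R}}
\newcommand{\e}{\varepsilon}
\newcommand{\ns}{\nabla^{\rm s}}
\newcommand{\jt}{\langle t\rangle}

\title{Inverse scattering for short range metrics\\ and on asymptotically conic manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that in dimension $n\geq 3$ the scattering operator at high energies determines
a short range Riemannian metric, the magnetic and electric potentials and the obstacles,
up to a diffeomorphism and a gauge transformation. The same holds for scattering metrics
on an asymptotically conic manifold with any given cross-section, for all but countably
many cone angles. The coefficients need not be known on any open set. The new step is a
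unique continuation theorem from infinity, which produces such a set. The BC-method then
finishes the proof.
\end{abstract}

\section{Introduction.}

Let $M$ be a connected smooth manifold of dimension $n\geq 3$ with a compact, possibly
empty, smooth boundary. Suppose that the complement of a compact subset of $M$ is
identified with $\{x\in\R^n:|x|>R_0\}$. On $M$ we take the operator
\begin{equation}\label{eq:1.1}
H=\sum_{j,k=1}^n\frac{1}{\sqrt{\det g}}\Big(-i\frac{\partial}{\partial x_j}+A_j\Big)
\sqrt{\det g}\,g^{jk}\Big(-i\frac{\partial}{\partial x_k}+A_k\Big)+V
\end{equation}
with the Dirichlet condition on $\partial M$. The metric $g$, the one-form $A$ and the
function $V$ are smooth and real. They are called short range if for some $\rho>1$ and
all $\alpha$
\begin{equation}\label{eq:1.2}
|\partial^\alpha(g_{jk}-\delta_{jk})|+|\partial^\alpha A_j|+|\partial^\alpha V|
\leq C_\alpha|x|^{-\rho-|\alpha|}.
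\end{equation}
We may take $\rho\leq2$. Throughout the paper $\chi$ is a smooth function equal to $0$ on
$(-\infty,1]$ and to $1$ on $[2,\infty)$. With $H_0=-\Delta$ on $\R^n$ and
$J=\chi(|x|/R_0)$, the wave operators and the scattering operator are
\begin{equation}\label{eq:1.3}
W_\pm=\mathop{\mbox{s-lim}}_{t\to\pm\infty}e^{itH}Je^{-itH_0},\qquad S=W_+^*W_-.
\end{equation}
We say that $S_1=S_2$ at high energies if they agree on the spectral subspace
$\{H_0>E_0\}$ for some $E_0>0$. Two operators $H_1,H_2$ on $M_1,M_2$ are called equivalent
if there are a diffeomorphism $\varphi:M_1\to M_2$ and a smooth function $c$ with $|c|=1$
such that
\begin{equation}\label{eq:1.4}
\varphi^*g_2=g_1,\qquad \varphi^*A_2=A_1-ic^{-1}dc,\qquad \varphi^*V_2=V_1.
\end{equation}

Our first result is the following.

\begin{theorem}\label{theo:1.1}
Let $H_1,H_2$ be operators of the form (\ref{eq:1.1}) on $M_1,M_2$ satisfying
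(\ref{eq:1.2}), and let $n\geq3$. Then $S_1=S_2$ at high energies if and only if $H_1$ and
$H_2$ are equivalent, with $\partial^\alpha(\varphi(x)-x)$ and $\partial^\alpha(c(x)-1)$
of order $O(|x|^{1-\rho-|\alpha|})$ for all $\alpha$.
\end{theorem}

Trapped geodesics, conjugate points and any topology are allowed. A basic special case is
the acoustic operator $-a(x)^2\Delta$ on $\R^n$ with $a-1$ short range. It is unitarily
equivalent to an operator (\ref{eq:1.1}) with $g=a^{-2}dx^2$. Here $\varphi$ is conformal,
so it is the identity by Liouville's theorem, and $S$ determines the speed $a$.

We shall deduce Theorem \ref{theo:1.1} from a result on conic ends. Let $(Y,h_0)$ be a
closed connected Riemannian manifold of dimension $n-1\geq2$, and let the complement of a
compact subset of $M$ be $(R_0,\infty)\times Y$. Put $g_0=dr^2+r^2h_0$. For a tensor $f$ let
$|f|_k=\sum_{j\leq k}r^j|\nabla_{g_0}^jf|_{g_0}$. We write $f\in S^{-\mu}$ if
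$|f|_k=O(r^{-\mu})$ for all $k$, and $S^{-\infty}=\bigcap_\mu S^{-\mu}$. We call $f$
tangential if its contraction with $\partial_r$ is zero. The operator $H$ is in normal form
if for large $r$
\begin{equation}\label{eq:1.5}
g=dr^2+r^2h(r),\quad g-g_0\in S^{-\e},\quad A\mbox{ is tangential},\quad A,V\in S^{-\rho},
\end{equation}
where $0<\e\leq1<\rho\leq2$. Conjugation by $w=r^{(n-1)/2}(\det h/\det h_0)^{1/4}$ turns
$H$ into
\begin{equation}\label{eq:1.6}
-\partial_r^2+r^{-2}L(r)+V,
\end{equation}
where $L(r)$ is a second order operator on $Y$ whose coefficients are bounded together
with all derivatives in $\log r$ and $y\in Y$. In this setting we define $S$ by
(\ref{eq:1.3}) with $H_0=-\partial_r^2$ on $\R\times Y$ and $J=\chi(r/R_0)w^{-1}$,
restricting $W_\pm$ to the subspace $\{\pm D_r>0\}$, $D_r=-i\partial_r$ (cf. [IN1]). The
fibers of $S$ are the scattering matrices of Melrose [M].

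We call $(Y,h_0)$ nonresonant if the self-adjoint generator of the geodesic flow on
$L^2(SY)$ has no integer eigenvalue $j$ with $|j|\geq2$. Negatively curved manifolds and
flat tori are nonresonant. For any $h_0$ the generator has at most countably many
eigenvalues. Hence $(Y,a^2h_0)$ is nonresonant for all $a>0$ outside a countable set.

\begin{theorem}\label{theo:1.2}
Let $H_1,H_2$ be in normal form with the same $(Y,h_0)$, and let $n\geq3$. Assume one of
the following:

(i) $g_1-g_2$, $A_1-A_2$ and $V_1-V_2$ belong to $S^{-\infty}$;

(ii) $(Y,h_0)$ is the unit sphere and $g_1-g_2\in S^{-\rho}$;

(iii) $(Y,h_0)$ is nonresonant, and $h_j,A_j,V_j$, $j=1,2$, are smooth functions of
$(1/r,y)$ up to $1/r=0$.

If $S_1=S_2$ at high energies, then $H_1$ and $H_2$ are equivalent, with $\varphi$ the
identity and $c=1$ for large $r$.
\end{theorem}

The metrics in (iii) are the scattering metrics of [M], written in the normal form of [JS].
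We do not treat $n=2$, nor resonant cones outside the cases (i) and (ii).

For the flat metric, uniqueness from high energy data goes back to Faddeev [F]; see also
[EW], and [ER] for exponentially decaying potentials at a fixed energy. If the coefficients
are known near infinity, the problem reduces to the hyperbolic inverse boundary problem.
That problem was solved by the BC-method ([B], [BK], [KKL]) and by Eskin's modification of
it ([E1], [E2]). The general results of [IL] likewise assume that one end is known. The
recent solution of the smooth anisotropic Calder\'on problem ([O], [CFKU]) also starts from
data at a finite distance. Without a known end, S\'a Barreto [SB1] proved uniqueness on
asymptotically hyperbolic manifolds. He raised the asymptotically Euclidean problem in
[SB2], and proved there the support theorem needed for his approach when the end is a
warped product. The asymptotic expansions of the coefficients were recovered in [JS] and
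[WY], and from geodesic data in [GLT]. To our knowledge Theorem \ref{theo:1.1} is new even
when $A=V=0$ and $g-\delta$ is in the Schwartz class.

The main point of the proof is that coefficients which agree to infinite order at infinity
agree exactly near infinity. We use a Carleman estimate with the weight $r^N$ for the ray
transform. Its proof rests on the idea of Uhlmann and Vasy [UV] of keeping only the rays
almost tangent to convex hypersurfaces. That idea was extended to tensors and lens data in
[SUV1], [SUV2], and given a semiclassical form in [V]. It was applied on conic ends in [VZ]
and [JV], to the linear problem for tensors with Gaussian type decay. The power weight lets
us dispense with such decay. We pass to the nonlinear problem by combining a quadratic
remainder with interpolation, as in [SU] and [GL], and then iterating in $N$.

In \S2 we obtain integrals over distant geodesics from $S$. The Carleman estimate is proved
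in \S3. In \S4 we show that $H_1=H_2$ near infinity, and in \S5 we recover the rest of the
manifold.

\section{The geodesics near infinity and the high energy limit.}

\begin{lemma}\label{lma:2.1}
An equivalence with the decay stated in Theorem \ref{theo:1.1} does not change $S$. Every
operator satisfying (\ref{eq:1.2}) can be brought to normal form by such an equivalence,
with (\ref{eq:1.2}) preserved.
\end{lemma}

{\bf Proof:} Let $U$ be the unitary operator given by $\varphi$ and $c$. Since
$\varphi(x)-x$ and $c-1$ tend to zero, $UJ-J$ is compact from $H^1$ to $L^2$. Hence
$(UJ-J)e^{-itH_0}\to0$ strongly, $U$ intertwines the wave operators, and $S$ is unchanged.

Let $\Gamma$ denote the Christoffel symbols of $g$. For $\omega\in S^{n-1}$ and large $r$
solve
\[
z(r,\omega)=-\int_r^\infty(t-r)\,\Gamma(t\omega+z)(\omega+\partial_tz,\omega+\partial_tz)\,dt
\]
by contraction. Differentiating the equation gives $z\in S^{1-\rho}$. The curves
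$\gamma_\omega(r)=r\omega+z$ are geodesics of unit speed. The product
$g(\partial_r\gamma_\omega,\partial_\omega\gamma_\omega)$ does not depend on $r$ and is
$O(r^{1-\rho})$, so it is zero. For large $R$ the map $x\mapsto x+\chi(|x|/R)z$ is
therefore a diffeomorphism of $M$ which brings $g$ to the form (\ref{eq:1.5}). A gauge
transformation equal to $\exp(i\int_r^\infty A(\partial_r)\,dr)$ for large $r$ then makes
$A$ tangential. \qed

By the chain rule for wave operators, the two definitions of $S$ in \S1 differ by fixed
unitary factors. So Theorem \ref{theo:1.1} follows from case (ii) of Theorem
\ref{theo:1.2}. From now on all operators are in normal form.

Put $s=\log r$. The geodesic equations are
\begin{equation}\label{eq:2.1}
\ddot s+\dot s^2=(h+\tfrac12\partial_sh)(\dot y,\dot y),\qquad
\nabla^h_{\dot y}\dot y+\dot s\,(2+h^{-1}\partial_sh)\dot y=0.
\end{equation}
Since $\partial_sh\to0$, for large $r$ they imply
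\begin{equation}\label{eq:2.2}
\tfrac32|\dot\gamma|_g^2\leq\frac{d^2}{dt^2}r^2\leq\tfrac52|\dot\gamma|_g^2.
\end{equation}
A far geodesic is a unit speed geodesic on which $r$ has a sufficiently large minimum $b$,
attained at $t=0$. Along it $r$ is comparable to $b+|t|$. For a symmetric $m$-tensor $f$,
$m=0,1,2$, write $f(\xi)=f(\xi,\dots,\xi)$ and
\[
If(\gamma)=\int_{-\infty}^\infty f(\dot\gamma(t))\,dt,\qquad e_f(b)=\sup_{r\geq b}|f|_1.
\]

Let $(p,\eta)$ be dual to $(r,y)$. The geodesic Hamiltonian is $\frac12p^2+q$, where
$q=\frac12r^{-2}|\eta|_h^2$. On a far geodesic
$\frac{d}{dt}\log|\eta|_h=O(r^{-1-\e})$, so $|\eta|_h$ is comparable to $b$. The point
\[
\zeta(t)=(r-tp,\,p,\,y,\,\eta)
\]
moves according to the Hamiltonian $q^t(r,p,y,\eta)=q(r+tp,y,\eta)$. We speak of rescaled
variables when $r,t,\eta$ have been divided by $b$. In these variables $q^t$ and all its
derivatives are $O(\jt^{-2})$ in a ball of fixed radius about $\zeta(t)$, uniformly in
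$\gamma$. Here $\jt=1+|t|$. Thus the limits $\zeta(\pm\infty)$ exist, and
$p=\pm1+O(\jt^{-2})$ as $t\to\pm\infty$.

\begin{lemma}\label{lma:2.2}
Let $f=g_2-g_1$ and let $\gamma_1$ be a far geodesic of $g_1$. There is a unit speed
geodesic $\gamma_2$ of $g_2$ with $\zeta_2(-\infty)=\zeta_1(-\infty)$, and in rescaled
variables $\mbox{\rm dist}(\zeta_1(t),\zeta_2(t))\leq Ce_f(b)$. If also
$\zeta_2(+\infty)=\zeta_1(+\infty)$, then
\begin{equation}\label{eq:2.3}
|If(\gamma_1)|\leq Cb\,e_f(b)^2.
\end{equation}
\end{lemma}

{\bf Proof:} We use rescaled variables and put $e=e_f(b)$, which is small. The gradient of
$q_2^t-q_1^t$ at $\zeta_1(t)$ is $O(e\jt^{-2})$. Since $\jt^{-2}$ is integrable, the first
assertion follows from Gronwall's inequality started at $t=-\infty$.

If the limits agree at both ends, we start from the nearer end and obtain
$\mbox{dist}(\zeta_1,\zeta_2)\leq Ce\jt^{-1}$. Since $\dot y_j=r_j^{-2}h_j^{-1}\eta_j$, in
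local coordinates
\begin{gather*}
|r_1-r_2|\leq Ce,\qquad |\dot r_1-\dot r_2|+|y_1-y_2|\leq Ce\jt^{-1},\\
|\dot y_j|\leq C\jt^{-2},\qquad |\dot y_1-\dot y_2|\leq Ce\jt^{-2}.
\end{gather*}
Moreover $r_1-r_2\to0$ at both ends, because $t(p_1-p_2)\to0$. Let $\gamma^\lambda(t)$,
$0\leq\lambda\leq1$, be the short geodesic of $dr^2+h_0$ from $\gamma_2(t)$ to
$\gamma_1(t)$. Put $G(\lambda,t)=g_2(\dot\gamma^\lambda)=\dot r^2+r^2h_2(\dot y)$. Then
$G(0,t)=1$ and $G(1,t)=1+f(\dot\gamma_1)$. The bounds above give
$|\partial_\lambda^2G|\leq Ce^2\jt^{-2}$. As $\gamma_2$ is a geodesic,
$\partial_\lambda G(0,t)$ is the $t$-derivative of
$2p_2(r_1-r_2)+2\eta_2(\partial_\lambda y^\lambda)|_{\lambda=0}$, which tends to zero at
both ends. Taylor's formula now gives $|\int f(\dot\gamma_1)dt|\leq Ce^2$. Undoing the
rescaling we get (\ref{eq:2.3}). \qed

The proof of the next lemma uses the interaction picture, in the spirit of [IN2].

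\begin{lemma}\label{lma:2.3}
Let $S_1=S_2$ at high energies. Then (\ref{eq:2.3}) holds for all far geodesics of $g_1$
in each of the following cases:

(a) $f=g_2-g_1$;

(b) $f=A_2-A_1$, if $g_1=g_2$ for large $r$;

(c) $f=V_2-V_1$, if $g_1=g_2$ and $A_1=A_2$ for large $r$.
\end{lemma}

{\bf Proof:} Fix the geodesic and let $\hbar\to0$. We first consider one operator, written
as (\ref{eq:1.6}), and its trajectory $\zeta(t)$. Let $U_0(t)=e^{-it\hbar H_0/2}$ and
$\chi_t=\chi(10r/(b+|t|))$. Let $\kappa$ be a smooth compactly supported real function of
$-\hbar^2\Delta_{h_0}$ whose symbol is $1$ near the closure of $\{(y(t),\eta(t))\}$. Put
\[
Q(t)=\tfrac12\hbar^2\,U_0(-t)\,\kappa\chi_t\,(r^{-2}L+V)\,\chi_t\kappa\,U_0(t).
\]
Conjugation by $U_0(t)$ replaces a function $a(r)$ by the Weyl quantization of $a(r+tp)$.
On the support of $\chi_t$ we have $r\geq\jt/10$. Therefore $\jt^{\rho}Q(t)$ is a bounded
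family of self-adjoint $\hbar$-pseudodifferential operators whose symbols are bounded with
all derivatives. Near $\zeta(t)$ the principal symbol of $Q(t)$ is $q^t$.

Let $\phi_-$ be a unit vector microlocalized at the point $\zeta(-\infty)$, with
$\hbar D_r$-spectrum near $-1$. Solve
\[
i\hbar\,\partial_t\phi=Q(t)\phi,\qquad\phi(-\infty)=\phi_-.
\]
In the time variable $\int^t\jt^{-\rho}dt$ this is an equation on a finite interval with a
bounded family of symbols. By Egorov's theorem ([Z], Chapter 11), $\phi(t)$ is
microlocalized at $\zeta(t)$, uniformly for $-\infty\leq t\leq\infty$.

Let $K(t)$ be a smooth family of operators with symbols supported close to $\zeta(t)$ and
equal to $1$ in a smaller ball of fixed radius about it. For $\pm t$ large we take $K(t)$
independent of $t$ and of the form $\alpha_\pm(\hbar D_r)\beta_\pm(r)K'_\pm$. Here
$\alpha_\pm,\beta_\pm\in C_0^\infty$, $\alpha_\pm$ is supported near $\pm1$, and $K'_\pm$
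acts in $y$. By nonstationary phase $(1-\chi_t)U_0(t)K(t)$ is
$O(\hbar^\infty\jt^{-\infty})$ from $L^2$ to $H^2$, and $(1-\kappa)K(t)=O(\hbar^\infty)$.
Also $\dot K\phi$ and $[K,Q]\phi$ are $O(\hbar^\infty\jt^{-\rho})$. Hence
$u=JU_0(t)K(t)\phi(t)$ satisfies
\[
\|(i\hbar\partial_t-\tfrac12\hbar^2H)u\|_{L^2(M)}=O(\hbar^\infty\jt^{-\rho}).
\]
Integrating the derivative of $e^{it\hbar H/2}u(t)$ over $\R$ gives
\begin{equation}\label{eq:2.4}
S\phi_-=\phi(+\infty)+O(\hbar^\infty).
\end{equation}

Apply this to $H_1,\gamma_1$ and to $H_2,\gamma_2$, with the same $\phi_-$ and with
$\gamma_2$ from Lemma \ref{lma:2.2}. We obtain
$\phi_1(+\infty)=\phi_2(+\infty)+O(\hbar^\infty)$. So $\zeta_1(+\infty)=\zeta_2(+\infty)$,
and (a) follows from Lemma \ref{lma:2.2}.

In (b) and (c) the two trajectories coincide, and we use the same cutoffs for both
operators. The function $d(t)=(\phi_1(t),\phi_2(t))$ satisfies
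\[
i\hbar\,\dot d=((Q_1-Q_2)\phi_1,\phi_2),\qquad d(-\infty)=1,\qquad
d(+\infty)=1+O(\hbar^\infty).
\]
In case (b) the family $\hbar^{-1}\jt^\rho(Q_2-Q_1)$ has bounded symbols, and the principal
symbol of $\hbar^{-1}(Q_2-Q_1)$ at $\zeta(t)$ is $f(\dot\gamma)$. Thus
$\dot d=if(\dot\gamma)d+o(1)\jt^{-\rho}$, and $e^{iIf(\gamma)}=1$. Since
$If(\gamma)=O(b^{1-\rho})$ is small, it is zero. In case (c) we get in the same way
$\dot d=\frac{i\hbar}{2}(f(\gamma)d+o(1)\jt^{-\rho})$. So
$d(+\infty)=1+\frac{i\hbar}{2}If(\gamma)+o(\hbar)$, and again $If(\gamma)=0$. \qed

\section{A Carleman estimate for the ray transform.}

In this section we work on the whole cylinder $X=\R_s\times Y$, $r=e^s$. We replace $h$ by
$h_0+\chi(r/R_1)(h-h_0)$ and keep the letters $h,g$. As $R_1\to\infty$, $h$ tends to $h_0$
uniformly on $X$ with all derivatives. We take $R_1$ so large that (\ref{eq:2.2}) holds
everywhere.

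In the time $d\tau=dt/r$ the unit speed geodesics define a flow on the unit sphere bundle
of $ds^2+h$. Its generator is bounded with all derivatives. For $p=\dot r$ we have
$ds/d\tau=p$ and $dp/d\tau\geq\frac12(1-p^2)$. Hence, if $|p(0)|\leq\frac12$,
\begin{equation}\label{eq:3.1}
s(\tau)-s(0)\geq|\tau|-C,\qquad
|\partial^\alpha(\mbox{flow})|\leq C_\alpha e^{C_\alpha|\tau|}.
\end{equation}

Let $N$ be large. We measure tensors by the metric
\[
\hat g=N^2ds^2+Nh_0,
\]
and $\|\cdot\|_k$ denotes the norm of $H^k(X,\hat g)$. For $x=(s,y)$, $|a|\leq1$ and an
$h_0$-unit vector $\theta\in T_yY$ put
\[
\xi=N^{-1}a\,\partial_s+N^{-1/2}\theta.
\]
The $\hat g$-orthonormal components of $\xi$ are $(a,\theta)$. Let $\gamma_\xi(\sigma)$ be
the $g$-geodesic with initial velocity $\xi$. By (\ref{eq:2.2}),
\begin{equation}\label{eq:3.2}
\frac{r(\gamma_\xi(\sigma))^2}{r(x)^2}\geq1+\frac{2a\sigma+\sigma^2/2}{N}.
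\end{equation}
Fix $\beta\in C_0^\infty(-1,1)$ with $\beta\geq0$ and $\beta(0)>0$. For an integer
$l\geq m$ define
\begin{equation}\label{eq:3.3}
Bf(x)=\Big(\int\!\!\int\!\!\int\beta(a)\,\xi^{\otimes j}\,f(\dot\gamma_\xi(\sigma))\,
d\sigma\,da\,d\theta\Big)_{0\leq j\leq l}.
\end{equation}
Let $\ns$ be the symmetrized covariant derivative of $g$. Along geodesics
$(\ns v)(\dot\gamma)=\frac{d}{d\sigma}v(\dot\gamma)$, so $B\ns v=0$ for $v\in C_0^\infty$.
When $m=0$ all terms containing $v$ or $\ns$ are to be omitted.

\begin{lemma}\label{lma:3.1}
There are $l,R_1,N_1,C$ such that for $N\geq N_1$ and every symmetric $m$-tensor
$f\in S^{-\infty}$ that vanishes for small $r$
\begin{equation}\label{eq:3.4}
\inf_{v\in C_0^\infty}\|r^N(f-\ns v)\|_0\leq C\|r^NBf\|_1.
\end{equation}
\end{lemma}

We need two lemmas for the proof. Put $B_N=r^NBr^{-N}$ and $P_N=r^N\ns r^{-N}$. Near a point
$(s_0,y_0)$ use the coordinates
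\begin{equation}\label{eq:3.5}
z_0=N(s-s_0),\qquad z'=\sqrt N\,y,
\end{equation}
where $y$ are normal coordinates of $h_0$ at $y_0$. Let $N,R_1\to\infty$. Then $\hat g$
tends to the Euclidean metric, and the equations (\ref{eq:2.1}) tend to
$\ddot z_0=|\dot z'|^2$, $\ddot z'=0$. The convergence is in $C^\infty$ on bounded sets,
uniformly in $(s_0,y_0)$. The limits of $B_N$ and $P_N$ are translation invariant operators
$B_\infty$ and $P_\infty$ on $\R^n$. To write their multipliers, regard a symmetric tensor as
a homogeneous polynomial in $(a,\theta)\in\R\times\R^{n-1}$. For
$\eta=(\eta_0,\eta')\in\R^n$ put $\nu=i\eta_0-1$. Then
\begin{align*}
B_\infty(\eta)F&=\Big(\int\!\!\int\!\!\int\beta(a)(a,\theta)^{\otimes j}
e^{\nu(a\sigma+\sigma^2/2)+i\sigma\eta'\cdot\theta}F(a+\sigma,\theta)\,
d\sigma\,da\,d\theta\Big)_{j\leq l},\\
P_\infty(\eta)v&=(\nu a+i\eta'\cdot\theta+|\theta|^2\partial_a)v.
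\end{align*}

\begin{lemma}\label{lma:3.2}
If $l$ is large enough, then for all $F\in L^2(\R^n)$
\begin{equation}\label{eq:3.6}
\|F\|_{L^2}\leq C(\|B_\infty F\|_{H^1}+\|P_\infty^*F\|_{H^{-1}}).
\end{equation}
\end{lemma}

{\bf Proof:} By Plancherel's theorem it is enough to show that for constant tensors $F$
\begin{equation}\label{eq:3.7}
|F|\leq C\big((1+|\eta|)|B_\infty(\eta)F|+(1+|\eta|)^{-1}|P_\infty(\eta)^*F|\big).
\end{equation}
The kernel of $B_\infty$ is smooth away from the origin and rapidly decreasing. Near the
origin it is $|z|^{1-n}$ times a smooth function of $(|z|,z/|z|)$; see (\ref{eq:3.8}) below.
So $B_\infty(\eta)$ is a classical symbol of order $-1$. The principal part of its component
$j=m$ is
\[
F\mapsto2\pi\int\!\!\int\beta(a)\,\delta(a\eta_0+\theta\cdot\eta')\,
(a,\theta)^{\otimes m}F(a,\theta)\,da\,d\theta.
\]
Suppose this vanishes. Pairing with $\overline F$ shows that $F(a,\theta)=0$ whenever
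$(a,\theta)\perp\eta$, $|\theta|=1$ and $\beta(a)>0$. Since $n\geq3$, the hyperplane
$\eta^\perp$ contains a vector $(0,\theta)$ with $|\theta|=1$. Thus $F$ vanishes on an open
cone in $\eta^\perp$, and hence on $\eta^\perp$. The principal part of $P_\infty(\eta)^*$ is a
multiple of the contraction with $\eta$. If it also annihilates $F$, then $F=0$. This proves
(\ref{eq:3.7}) outside a ball that does not depend on $l$.

Now fix $\eta$. Suppose that $P_\infty(\eta)^*F=0$ and that $B_\infty(\eta)F=0$ for every $l$.
Polynomials in $(a,\theta)$ are dense, so the integral in $\sigma$ vanishes wherever
$\beta(a)>0$. In particular
\[
\int e^{\nu\sigma^2/2+i\sigma\eta'\cdot\theta}F(\sigma,\theta)\,d\sigma=0,\qquad|\theta|=1.
\]
Since $\nu\neq0$, we can remove the powers of $a$ from $F$ one at a time, starting with the
highest, and write $F=P_\infty(\eta)v+F_0(\theta)$. The first term contributes the integral
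of a derivative. The second contributes $F_0(\theta)$ times a nonzero Gaussian integral.
Hence $F_0=0$ and $|F|^2=(v,P_\infty(\eta)^*F)=0$.

The tensors form a finite dimensional space, so a finite $l$ already gives injectivity at
this $\eta$, and then in a neighborhood of it. By compactness one $l$ serves on the whole
ball. \qed

Let $B_N^T$ and $B_\infty^T$ be obtained by inserting the factor $1-\chi(|\sigma|/T)$ in the
integrals.

\begin{lemma}\label{lma:3.3}
For large $T$ and $N\geq N(T)$ the norm of $B_N-B_N^T$ from $L^2$ to $H^1$ is at most
$Ce^{-cT^2}$, with $C,c>0$ independent of $T,N,R_1$. The same is true of
$B_\infty-B_\infty^T$.
\end{lemma}

{\bf Proof:} Choose $\delta>0$ so small that $\exp_x$ is a diffeomorphism, uniformly in $x$,
on vectors of length at most $4\delta$ in the metric $ds^2+h_0$. Split the integral once
more by means of $\chi(|\sigma|/\delta\sqrt N)$.

Consider first the part $T\leq\sigma\leq2\delta\sqrt N$; negative $\sigma$ are treated in
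the same way. Put $\tilde x=(\tilde s,\tilde y)=\gamma_\xi(\sigma)$, $u=\sigma\xi$ and
$\tilde u=\sigma\dot\gamma_\xi(\sigma)$. Then $u=\exp_x^{-1}\tilde x$ and
$\tilde u=-\exp_{\tilde x}^{-1}x$ are smooth functions of $(x,\tilde x)$ that do not depend on
$N$. Their $s$-components differ from $\tilde s-s$ by functions vanishing to second order on
the diagonal. The distance from $x$ to $\tilde x$ in $ds^2+h_0$ is $O(\sigma/\sqrt N)$. It
follows that the $\hat g$-orthonormal components of $u$ and $\tilde u$ are $O(\sigma^2)$, and
that their derivatives $N^{-1}\partial_s$, $N^{-1/2}\partial_y$ are $O(\sigma)$.

The components of $u$ are $(\sigma a,\sigma\theta)$. So $d\sigma\,da\,d\theta$ equals
$\sigma^{1-n}d\mbox{vol}_{\hat g}(\tilde x)$ times a Jacobian that is bounded with its
derivatives. By (\ref{eq:3.2}) the weight satisfies $e^{-N(\tilde s-s)}\leq e^{-c\sigma^2}$.
Also $d_{\hat g}(x,\tilde x)\leq C\sigma^2$. Hence the kernel of this part and its
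$\hat g$-gradient in $x$ are bounded by
\[
C\sigma^Ce^{-c\sigma^2}\leq C'e^{-c'T^2}e^{-c'd_{\hat g}(x,\tilde x)}.
\]
A $\hat g$-ball of radius $d$ has volume at most $Cd^n$, so Schur's test gives the required
bound. The same computation with $\tilde z-z=(a\sigma+\sigma^2/2,\sigma\theta)$ applies to
all of $B_\infty-B_\infty^T$.

In the part $|\sigma|\geq\delta\sqrt N$ there may be conjugate points, and we argue
differently. We use the norms of $ds^2+h_0$, which costs a power of $N$. By a partition of
unity split the operator into blocks with $|s-i|<1$ and $|\tilde s-i-j|<1$, where $i,j$ are
integers. By (\ref{eq:3.2}), $\tilde s-s\geq c(1+|j|)$ on the support of a block. Cover the
sphere bundles over the two slabs by a bounded number of short flow boxes whose ends lie on
level sets of $r\dot r$. This function increases along geodesics, so a geodesic crosses each
box at most once. The bilinear form of the block is then a finite sum of terms
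\[
\int\!\!\int\!\!\int\alpha(\gamma,\tau,\tilde\tau)\,F(\gamma(\tilde\tau))\,G(\gamma(\tau))\,
d\tau\,d\tilde\tau\,d\gamma,
\]
where $\gamma$ runs over the geodesics crossing two given boxes, and $\tau,\tilde\tau$ are the
flow parameters in these boxes. By (\ref{eq:3.1}), the map between the two parametrizations
of these geodesics and its inverse have derivatives $O(e^{C|j|})$. The derivatives of
$\alpha$, which contains the weight, are $O(N^Ce^{C|j|-cN(1+|j|)})$.

Expand $\alpha$ in a Fourier series in $\tilde\tau$. This writes the form as a rapidly
convergent sum of pairings of weighted ray transforms of $F$ and of $G$ over short segments.
Such a transform $\mathcal I$ maps $H^k_{comp}$ to $H^{k+1/2}$ for every real $k$, since
$\mathcal I^*(1-\Delta)^{k+1/2}\mathcal I$ is a pseudodifferential operator of order $2k$
(see [Gu]). Its norm is bounded by finitely many derivatives of the weight, uniformly for our
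metrics. Taking $k=0$ for $F$ and $k=-1$ for $G$, we see that the block has norm
$O(N^Ce^{C|j|-cN(1+|j|)})$ from $L^2$ to $H^1$. For fixed $j$ the blocks have bounded overlap,
and the sum over $j$ tends to zero as $N\to\infty$. \qed

{\bf Proof of Lemma \ref{lma:3.1}:} Let $T$ be fixed for the moment. In the coordinates
(\ref{eq:3.5}) write $\gamma_\xi(\sigma)-z=\sigma Z$. As $N,R_1\to\infty$, $Z$ tends smoothly
to $(a+\sigma/2,\theta)$. For this limit the map
$(\sigma,a,\theta)\mapsto(\sigma|Z|,Z/|Z|)$ is an embedding of
$[0,2T]\times[-1,1]\times S^{n-2}$. So it is an embedding for large $N,R_1$ as well, and
similarly for $\sigma\leq0$. Therefore $B_N^T$ has a kernel
\begin{equation}\label{eq:3.8}
|\tilde z-z|^{1-n}\,k\Big(z,|\tilde z-z|,\frac{\tilde z-z}{|\tilde z-z|}\Big),
\end{equation}
where $k$ is smooth, vanishes for $|\tilde z-z|\geq C_T$, and converges in $C^\infty$ to the
corresponding function for $B_\infty^T$. A kernel (\ref{eq:3.8}) defines a pseudodifferential
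operator of order $-1$ whose norm from $L^2$ to $H^1$ is bounded by finitely many derivatives
of $k$. Thus on tensors supported in a ball of fixed radius $L$ we have
$B_N^T\to B_\infty^T$ in the norm $L^2\to H^1$. Also $P_N^*\to P_\infty^*$ there in the norm
$L^2\to H^{-1}$. By Lemmas \ref{lma:3.2} and \ref{lma:3.3}, for large $T$ and such tensors,
\begin{equation}\label{eq:3.9}
\|F\|_0\leq C_1(\|B_N^TF\|_1+\|P_N^*F\|_{-1}).
\end{equation}
Here $C_1$ is independent of $T$ and $L$, while $N$ and $R_1$ must be large depending on
$T$ and $L$.

Take functions $\psi_i$ supported in $\hat g$-balls of radius $L$, with $\sum\psi_i^2=1$,
$|\nabla\psi_i|\leq C/L$, and with bounded overlap of the doubled balls. The kernel of
$[B_N^T,\psi_i]$ and its gradient are bounded by $C_TL^{-1}|\tilde z-z|^{1-n}$, and
$[P_N^*,\psi_i]=O(L^{-1})$. Apply (\ref{eq:3.9}) to $\psi_iF$, square and sum. If $L$ is large
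in terms of $T$, the commutators are absorbed. We obtain (\ref{eq:3.9}) for all
$F\in L^2(X)$, with a constant $C_2$ that is still independent of $T$. Now fix $T$ so that
the bound in Lemma \ref{lma:3.3} is less than $1/(2C_2)$, then fix $L$, and then $R_1$ and
$N_1$. This gives
\begin{equation}\label{eq:3.10}
\|F\|_0\leq2C_2(\|B_NF\|_1+\|P_N^*F\|_{-1}),\qquad F\in L^2(X).
\end{equation}

Finally let $F$ be the projection of $r^Nf$ on the orthogonal complement of $P_NC_0^\infty$.
Then $P_N^*F=0$, and $\|F\|_0$ is the left side of (\ref{eq:3.4}). The operator $B_N$ is
bounded from $L^2$ to $H^1$ and vanishes on $P_NC_0^\infty$, so $B_NF=r^NBf$. Hence
(\ref{eq:3.10}) implies (\ref{eq:3.4}). \qed

\section{The local step at infinity.}

In this section $g$ is a metric of the form (\ref{eq:1.5}). The symmetric $m$-tensor $f$,
$m\leq2$, is tangential and satisfies (\ref{eq:2.3}) on all far geodesics of $g$.

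\begin{lemma}\label{lma:4.1}
If $f\in S^{-\infty}$, then $f=0$ for large $r$.
\end{lemma}

{\bf Proof:} We modify $g$ for $r\leq2R_1$ as in \S3. Let $N$ and $R$ be larger than certain
fixed numbers, and suppose that
\begin{equation}\label{eq:4.1}
|f|_0\leq(R/r)^N\quad\mbox{for } r\geq R.
\end{equation}
We shall show that (\ref{eq:4.1}) then holds with $N,R$ replaced by
\begin{equation}\label{eq:4.2}
1.3N,\qquad R\,(NR)^{C/N}.
\end{equation}
All constants below may depend on $f$, but not on $N$ or $R$.

Each $|f|_k$ is bounded. Interpolation on the shells $\lambda\leq r\leq2\lambda$ therefore
gives
\begin{equation}\label{eq:4.3}
|f|_2\leq C(R/r)^{0.99N},\qquad r\geq R.
\end{equation}
Put $f_1=\chi(N\log(r/R))f$. For a $g$-unit vector $\omega$ at $x$ with
$|dr(\omega)|\leq2N^{-1/2}$, let $\Phi(x,\omega)$ be the value of $If_1$ on the geodesic
determined by $\omega$. By (\ref{eq:2.2}) this geodesic has $b\geq r(1-C/N)$, where $r=r(x)$.
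Derivatives of $\Phi$ are taken on the sphere bundle of $ds^2+h$.

If $r\geq Re^{C_3/N}$ with a suitable $C_3$, then $f_1=f$ along the geodesic. From
(\ref{eq:2.3}), (\ref{eq:3.1}) and (\ref{eq:4.3}) we get
\[
|\Phi|\leq Cr(R/r)^{1.98N},\qquad|\partial^2\Phi|\leq Cr(R/r)^{0.99N}.
\]
We interpolate on balls of radius $1/N$. For $|dr(\omega)|\leq N^{-1/2}$ and
$r\geq Re^{2C_3/N}$ this gives
\begin{equation}\label{eq:4.4}
|\Phi|+|\partial\Phi|\leq CNr(R/r)^{1.48N}.
\end{equation}
For smaller $r$ we use only (\ref{eq:3.1}) and (\ref{eq:4.3}), which give
\begin{equation}\label{eq:4.5}
|\Phi|+|\partial\Phi|\leq CNR(R/r)^C.
\end{equation}

Now use $\hat g$ and $B$ with the parameter $N'=1.4N$. The unit vectors in the directions
occurring in (\ref{eq:3.3}) satisfy $|dr(\omega)|\leq N^{-1/2}$. Hence $Bf_1$ and its gradient
are bounded by $N^Cr^{m-1}\sup_\omega(|\Phi|+|\partial\Phi|)$. By (\ref{eq:4.4}) and
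(\ref{eq:4.5}),
\[
\|(r/R)^{N'}Bf_1\|_1\leq(NR)^C.
\]
Lemma \ref{lma:3.1} provides $v\in C_0^\infty$ such that
\begin{equation}\label{eq:4.6}
f_1=G+\ns v,\qquad\|(r/R)^{N'}G\|_0\leq(NR)^C.
\end{equation}

We estimate $v$ from the fact that $f_1$ is tangential. If $m=1$, then
$\partial_rv=-G(\partial_r)$. If $m=2$, write the vector field dual to $v$ as
$v_0\partial_r+v'$, with $v'$ tangent to $Y$. Then
\[
\partial_rv_0=-G_{rr},\qquad
r^2\sum_\beta h_{\alpha\beta}\,\partial_rv'^\beta=-2G_{r\alpha}-\partial_{y_\alpha}v_0.
\]
Integrate these equations from infinity. This bounds $v$ (if $m=1$) and $v_0$ in $L^2(Y)$,
and $v'$ in $H^{-1}(Y)$. The tangential components of $\ns v$ contain no $r$-derivative and at
most one $y$-derivative of these quantities. So for every $m\leq2$ and $\lambda\geq Re^{2/N}$
\[
\|f\|_{L^2([\lambda,2\lambda];H^{-2}(Y))}\leq(NR)^C(R/\lambda)^{N'-C}.
\]
Interpolating again with the bounds for $|f|_k$, with the exponent $0.99$, we obtain
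\[
|f|_0\leq(NR)^C(R/r)^{1.3N},\qquad r\geq Re^{2/N}.
\]
This proves the step (\ref{eq:4.2}).

Choose a large $N^{(0)}$. Since $f\in S^{-\infty}$, (\ref{eq:4.1}) holds for $N^{(0)}$ and some
large $R^{(0)}$. Repeating the step we get (\ref{eq:4.1}) for $N^{(k)}=1.3^kN^{(0)}$ and
numbers $R^{(k)}$ with
\[
\log R^{(k+1)}=\Big(1+\frac{C}{N^{(k)}}\Big)\log R^{(k)}+\frac{C\log N^{(k)}}{N^{(k)}}.
\]
The series $\sum\log N^{(k)}/N^{(k)}$ converges. So $R^{(k)}$ increases to a finite limit,
and $f=0$ when $r$ exceeds this limit. \qed

It remains to obtain the rapid decay. The weighted integrals over $[0,\pi]$ in the next
proof are those of [JS] and [GLT].

\begin{lemma}\label{lma:4.2}
We have $f\in S^{-\infty}$ in each of the following cases:

(a) $(Y,h_0)$ is nonresonant, $r^{-m}f$ is smooth in $(1/r,y)$ up to $1/r=0$, and
$f\in S^{-1}$ if $m=2$, $f\in S^{-2}$ if $m\leq1$;

(b) $(Y,h_0)$ is the unit sphere and $f\in S^{-\mu}$ for some $\mu>1$.
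\end{lemma}

{\bf Proof:} Suppose $f\in S^{-\mu}$, where $\mu\geq1$ and $\mu+m>1$. Let $\gamma_0$ be a far
geodesic of the cone $g_0$. Lemma \ref{lma:2.2}, applied to $g_0$ and $g$, gives a geodesic
$\gamma$ of $g$ with $\mbox{dist}(\zeta,\zeta_0)\leq Cb^{-\e}$ in rescaled variables. As $f$ is
tangential,
\[
|f(\dot\gamma)-f(\dot\gamma_0)|\leq Cb^{-\mu-\e}(1+|t|/b)^{-\mu-m}.
\]
By (\ref{eq:2.3}), $|If(\gamma)|\leq Cb^{1-2\mu}$. Hence
\begin{equation}\label{eq:4.7}
|If(\gamma_0)|\leq Cb^{1-\mu-\e}.
\end{equation}

(a) Let $r^{m-k}F$ be the leading term of $f$, where $F$ is a tensor on $Y$. The geodesics of
the cone are $r=b/\sin\tau$, $y=y(\tau)$, $0<\tau<\pi$, where $y(\tau)$ is a unit speed
geodesic of $h_0$. Take $\mu=k$ in (\ref{eq:4.7}) and let $b\to\infty$. We get
\[
\int_0^\pi\sin^d\tau\;F(\dot y(\tau))\,d\tau=0,\qquad d=k+m-2\geq0,
\]
for every such geodesic. Regard $F$ as an element of $L^2(SY)$. Its spectral measure for the
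geodesic flow is then carried by the real zeros of
\[
\int_0^\pi\sin^d\tau\;e^{ij\tau}d\tau=
\frac{\pi\,d!\,e^{ij\pi/2}}{2^d\,\Gamma(1+\frac{d+j}2)\,\Gamma(1+\frac{d-j}2)}.
\]
These zeros are $j=\pm(d+2),\pm(d+4),\dots$, and none of them is an eigenvalue. So $F=0$, and
all terms of the expansion of $f$ vanish.

(b) We use Cartesian coordinates, in which the $\gamma_0$ are straight lines. For vectors
$e_1,e_2$ define $K(x;e_1,e_2)$, for $m=0,1,2$ respectively, as
\begin{gather*}
f,\qquad\partial_{e_1}f(e_2)-\partial_{e_2}f(e_1),\\
\partial_{e_1}^2f(e_2,e_2)-2\partial_{e_1}\partial_{e_2}f(e_1,e_2)+\partial_{e_2}^2f(e_1,e_1).
\end{gather*}
A change of basis in the span of $e_1,e_2$ multiplies $K$ by the $m$-th power of the
determinant.

Let $|x|=\lambda$ be large. Take a two-plane through $x$ at distance at least $\lambda/2$ from
the origin. Restrict $f$ to it and put $\tilde f(u)=\lambda^\mu f(x+\lambda u)$, $u\in\R^2$.
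Then $|\partial^\alpha\tilde f|\leq C_\alpha(1+|u|)^{-\mu-|\alpha|}$, and by (\ref{eq:4.7}) the
integrals of $\tilde f$ over all lines are $O(\lambda^{-\e})$. Let $\tilde K$ be formed from
$\tilde f$ with an orthonormal basis. Up to sign, the Radon transform of $\tilde K$ is the
$m$-th derivative of these integrals with respect to the offset of the line. Let $\psi_\delta$
be a radial mollifier at the scale $\delta$. By the Radon inversion formula,
$(\psi_\delta*\tilde K)(0)$ is an integral of the line integrals of $\tilde f$ against a function
of $L^1$-norm $C\delta^{-m-1}$. The formula applies by dominated convergence, since $\mu>1$.
Hence
\[
|\tilde K(0)|\leq C(\delta+\lambda^{-\e}\delta^{-3})\leq C\lambda^{-\e/4}
\qquad\mbox{for }\delta=\lambda^{-\e/4}.
\]
This means that
\begin{equation}\label{eq:4.8}
|K(x;e_1,e_2)|\leq C|x|^{-\mu-m-\e/4}.
\end{equation}
Since $n\geq3$, there is an orthonormal pair orthogonal to $x$. We have proved (\ref{eq:4.8})
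for $(e_1,e_2)$ in a ball of fixed radius about this pair. As $K$ is a polynomial of bounded
degree in $(e_1,e_2)$, (\ref{eq:4.8}) holds for all unit vectors $e_1,e_2$.

Take $x=r\omega$, $e_1=\omega$, $e_2=e\perp\omega$, and let $\phi(r)$ be the value of $f(e)$ at
$r\omega$. Differentiate in the direction $e$ the identity saying that the contraction of $f$
with $x$ is zero. For $m=1$ this gives $\partial_ef(\omega)=-\phi/r$. For $m=2$ it gives
$\partial_ef(\omega,e)=-\phi/r$ and $\partial_e^2f(\omega,\omega)=2\phi/r^2$. So in all three
cases
\[
K(r\omega;\omega,e)=r^{-1}\partial_r^m(r\phi).
\]
Since $\mu>1$, $r\phi$ and its derivative tend to zero. Integrating (\ref{eq:4.8}) from infinity
we find $|f|_0=O(r^{-\mu-\e/4})$. By interpolation $f\in S^{-\mu-\e/8}$, and repetition gives
$f\in S^{-\infty}$. \qed

Now let the hypotheses of Theorem \ref{theo:1.2} hold. The tangential tensor $g_2-g_1$ satisfies
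(\ref{eq:2.3}) by Lemma \ref{lma:2.3}(a). It belongs to $S^{-\infty}$, by assumption in case (i)
and by Lemma \ref{lma:4.2} in cases (ii) and (iii). By Lemma \ref{lma:4.1} it vanishes for large
$r$. Using Lemma \ref{lma:2.3}(b) we can repeat this for $A_2-A_1$, and then, using Lemma
\ref{lma:2.3}(c), for $V_2-V_1$. Thus we have obtained:

\begin{lemma}\label{lma:4.3}
Under the hypotheses of Theorem \ref{theo:1.2} there is $R$ such that $g_1=g_2$, $A_1=A_2$ and
$V_1=V_2$ for $r\geq R$.
\end{lemma}

{\bf Remark 4.1} Condition (\ref{eq:2.3}) holds in particular when $If=0$ on far geodesics. So
Lemma \ref{lma:4.1} contains a theorem of Helgason's type [He] for every asymptotically conic
metric with $n\geq3$: a rapidly decreasing function with zero integrals over all far geodesics
has compact support.

\section{The global step.}

We recall three standard facts of direct scattering theory for an operator in normal form. Let
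$G(z)=(H-z)^{-1}$.

(D1) The operators $W_\pm$ are isometries onto the spectral subspace $\{H>0\}$. In particular $S$
is unitary.

(D2) For $E>0$ the limits $G(E\pm i0):H^{-1}_{comp}\to H^1_{loc}$ exist and are continuous in
$E$. Thus $\Pi(E)=\frac1{2\pi i}(G(E+i0)-G(E-i0))$ is the spectral density of $H$.

(D3) (Rellich's theorem.) If $F\in H^{-1}_{comp}$ vanishes for $r>R$ and $\Pi(E)F=0$, then
$G(E+i0)F$, being both outgoing and incoming, vanishes for $r>R$.

For $\R^n$ see [Ho], Chapter XXX and Theorem 17.2.8, and for conic ends see [M], [IN1], [IS]. The
last three papers are written for $A=0$. A short range first order term and a compact obstacle do
not affect their proofs.

Let $R$ be as in Lemma \ref{lma:4.3}, and large enough for (\ref{eq:1.5}) to hold when $r\geq R$.
Put $\Omega_j=M_j\setminus\{r>R+3\}$ and $\Gamma_0=\{r=R+3\}$. Suppose $E$ is not a Dirichlet
eigenvalue of $H_j$ in $\Omega_j$. Let $\Lambda_j(E)$ map $u|_{\Gamma_0}$ to
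$\partial_ru|_{\Gamma_0}$, where $(H_j-E)u=0$ in $\Omega_j$ and $u=0$ on $\partial M_j$.

\begin{lemma}\label{lma:5.1}
$\Lambda_1(E)=\Lambda_2(E)$ for all complex $E$ outside the two Dirichlet spectra.
\end{lemma}

{\bf Proof:} Regard $\chi_R=\chi(r-R)$ as a map from $L^2(M_1)$ to $L^2(M_2)$. The operator
$K=H_2\chi_R-\chi_RH_1$ has order one, and its coefficients are supported in $R+1\leq r\leq R+2$.
Let $f_j\in C_0^\infty(M_j)$, let $\alpha\in C_0^\infty(E_0,\infty)$ be real, and put
$\psi_j=\alpha(H_j)f_j$. By (D1), $\psi_j=W_\pm^{(j)}\phi_j^\pm$ with $\phi_j^+=S_j\phi_j^-$. The
function
\[
(\chi_Re^{-itH_1}\psi_1,e^{-itH_2}\psi_2)
\]
tends to $(\phi_1^\pm,\phi_2^\pm)$ as $t\to\pm\infty$. The two limits are equal, because $S_1$ and
$S_2$ are the same unitary operator at these energies. So the derivative of this function has zero
integral. By (D2) and Plancherel's theorem this says that
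\[
\int\alpha(E)^2\,(K\Pi_1(E)f_1,\Pi_2(E)f_2)\,dE=0.
\]
Since $\alpha$ and $f_2$ are arbitrary, $\Pi_2(E)Ku_1=0$ for $E>E_0$ and $u_1=\Pi_1(E)f_1$. The
function
\[
u_2=\chi_Ru_1-G_2(E+i0)Ku_1
\]
solves $(H_2-E)u_2=0$ and vanishes on $\partial M_2$. By (D3) it equals $u_1$ for $r>R+2$. So if
$E>E_0$ lies outside the Dirichlet spectra, $\Lambda_1(E)$ and $\Lambda_2(E)$ agree on the traces
of all such $u_1$.

These traces are dense in $H^{1/2}(\Gamma_0)$. Indeed, let $\phi\in H^{-1/2}(\Gamma_0)$ annihilate
them, and put $F=\phi\,\delta_{\Gamma_0}\in H^{-1}_{comp}$. Then $\Pi_1(E)F=0$. By (D3) the
$H^1_{loc}$ function $G_1(E+i0)F$ vanishes outside $\Omega_1$. It therefore solves the homogeneous
Dirichlet problem in $\Omega_1$, so it is zero and $\phi=0$.

Thus $\Lambda_1(E)=\Lambda_2(E)$ on an interval. Both are meromorphic in $E$, and the lemma
follows. \qed

The last ingredient is the uniqueness theorem for the hyperbolic inverse problem. For domains in
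$\R^n$ it is Theorem 1.1 of [E2]. For manifolds see [KKL] and Theorem 1.1 of [KOP].

\begin{theorem}\label{theo:5.1}
Let $\Omega_1,\Omega_2$ be compact connected smooth manifolds whose boundaries have a common
nonempty open part $\Gamma_0$. Let $H_j$ be operators (\ref{eq:1.1}) on $\Omega_j$ with smooth real
coefficients. Suppose the Dirichlet-to-Neumann operators of $\partial_t^2+H_j$, with zero initial
data and with Dirichlet data supported in $\Gamma_0$, agree on $\Gamma_0\times(0,\infty)$. Then
(\ref{eq:1.4}) holds for a diffeomorphism $\varphi:\Omega_1\to\Omega_2$ and a function $c$,
$|c|=1$, such that $\varphi$ is the identity and $c=1$ on $\Gamma_0$.
\end{theorem}

{\bf Proof of Theorem \ref{theo:1.2}:} For large $\lambda$ the Laplace transform in $t$ turns the
hyperbolic Dirichlet-to-Neumann operator of $\Omega_j$ into $\Lambda_j(-\lambda^2)$. By Lemma
\ref{lma:5.1} the two hyperbolic operators agree, and Theorem \ref{theo:5.1} gives $\varphi$ and
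$c$ on $\Omega_1$.

Near $\Gamma_0$ we have $g_1=g_2$. The isometry $\varphi$ fixes $\Gamma_0$ and preserves the normal
geodesics, so it is the identity near $\Gamma_0$. Since $A_1=A_2$ there, $dc=0$ and $c=1$ near
$\Gamma_0$. Extend $\varphi$ by the identity and $c$ by $1$ to $r>R+3$. The extensions are smooth,
and by Lemma \ref{lma:4.3} they satisfy (\ref{eq:1.4}) on all of $M_1$. This proves Theorem
\ref{theo:1.2}. In view of Lemma \ref{lma:2.1}, it also proves Theorem \ref{theo:1.1}. \qed

\end{document}
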